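\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\s}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hh}{\hat H}

\title[Riesz energies beyond the critical exponent]{The second term of the minimal Riesz energy\\ at and beyond the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
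\maketitle

\begin{abstract}
We study the minimal Riesz $s$-energy of $N$ points in dimension $d$ for $s\ge d$, where the continuous energy is infinite. On the sphere we prove, in every dimension, the two-term expansions predicted by Brauchart, Hardin and Saff for $s=d$ and for $d<s<d+\frac45$. In dimensions $8$ and $24$ we find the exact range of validity of the prediction: it is true for $s<d+1$ and false for $d+1\le s<d+2$.

In smooth Euclidean domains of any dimension we obtain the second term for all $d\le s<d+1$. It is given by the fractional perimeter of the domain, and by its $0$-fractional perimeter when $s=d$. The proofs rest on a renormalization of the energy that is regular across $s=d$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $d\ge2$ and $s>0$. The Riesz energy of a finite set $X$ is
\[
E_s(X):=\sum_{x\ne y\in X}\frac1{|x-y|^s}\,.
\]
We denote by $\E_s(N)$ its minimum among the $N$-point subsets of the unit sphere $\Sp^d\subset\R^{d+1}$. For $s<d$ the leading term of $\E_s(N)$ is $V_sN^2$, where
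\[
V_s:=2^{d-s-1}\frac{\Gamma(\frac{d+1}2)\Gamma(\frac{d-s}2)}{\sqrt\pi\,\Gamma(d-\frac s2)}
\]
is the energy of the uniform probability measure. For $s>d$ this energy is infinite, and the leading term is $C_{s,d}|\Sp^d|^{-s/d}N^{1+s/d}$, where $C_{s,d}>0$ is the universal constant of \cite{HS}.

Brauchart, Hardin and Saff \cite{BHS} predicted that the two terms exchange roles when $s$ crosses $d$, with $V_s$ defined by analytic continuation. That is, for $d<s<d+2$,
\begin{equation}\label{conj1}
\E_s(N)=\frac{C_{s,d}}{|\Sp^d|^{s/d}}\,N^{1+s/d}+V_sN^2+o(N^2)\,.
\end{equation}
At $s=d$ the poles of the two coefficients should cancel and leave
\begin{equation}\label{conj2}
\E_d(N)=\frac{\omega_d}{|\Sp^d|}\,N^2\log N+C_{d,d}N^2+o(N^2)\,,\qquad
C_{d,d}=\lim_{s\to d^+}\Big(V_s+\frac{C_{s,d}}{|\Sp^d|^{s/d}}\Big),
\end{equation}
where $\omega_d$ is the volume of the unit ball of $\R^d$. See \cite[Conjectures 3 and 5]{BHS}, \cite[Section 6.6]{book} and \cite{Man}. Conjecture 3 is printed with the remainder $o(N^{1+s/d})$, which for $s>d$ absorbs $V_sN^2$. Formula \eqref{conj1} is the form in which $V_sN^2$ is ``the conjectured second term'' of \cite[Section 3.2]{BHS}.

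The first term in \eqref{conj2} was found in \cite{KS}, and the bounds in \cite{BHS,BMO} show that the remaining part is $O(N^2)$. On $\Sp^2$, upper bounds for the constant were recently improved in \cite{LG}, and Steinerberger \cite{St} constructed configurations attaining its conjectured value. Lattices are optimal in flat space for $d=8,24$ \cite{CKMRV}, and the same has been announced for $d=2$ \cite{OAI}. We refer to \cite{Lew} for a survey of the flat problem. To our knowledge, neither \eqref{conj1} nor \eqref{conj2} was known for any $s\ge d\ge3$.

We prove that \eqref{conj2} holds in every dimension, and that \eqref{conj1} holds in every dimension for $d<s<d+\frac45$ (Theorem \ref{sphere}). No information on the structure of the minimizers is needed for this. In dimensions $8$ and $24$ we settle \eqref{conj1} completely: it is true if and only if $s<d+1$ (Theorem \ref{sharp}). The obstruction is a positive term of order at least $N^{1+(s-1)/d}$, due to the defects that curvature forces on the crystal.

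Our starting point is the renormalization of De Luca, Novaga and Ponsiglione \cite{DNP}. For $\s\in[0,1)$ they consider
\[
\hh^\s(\Omega):=\int_\Omega\int_{B_1(x)\setminus\Omega}\frac{\ud y\ud x}{|x-y|^{d+\s}}-\int_\Omega\int_{\Omega\setminus B_1(x)}\frac{\ud y\ud x}{|x-y|^{d+\s}}\,.
\]
For $\s>0$ this equals $H^\s(\Omega)-\frac{d\omega_d}\s|\Omega|$, where $H^\s(\Omega):=\int_\Omega\int_{\R^d\setminus\Omega}|x-y|^{-d-\s}$ is the fractional perimeter. For $\s=0$ it defines the \emph{$0$-fractional perimeter}. Thus a divergent Riesz self-energy is a core term proportional to the volume, minus a fractional perimeter, and the decomposition is regular at $\s=0$.

We apply this idea with $\s=s-d$, the role of the core radius being played by the distance between neighboring points. After the continuous self-energy is subtracted, cutting a configuration into cells costs only a surface term. The subtracted quantity then reappears as the second term of the expansion. On the sphere it is $V_sN^2$. In a smooth domain $\Omega\subset\R^d$ of unit volume it is $-H^\s(\Omega)N^2$, or $-\hh^0(\Omega)N^2$ if $\s=0$, and here we reach all $\s<1$ in every dimension (Theorem \ref{domain}).

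Several other ideas are borrowed. The splitting into Gaussians is Ewald's, and its combination with linear programming bounds appears in \cite{PS}. Lemma \ref{GS} is a hypersingular relative of the Graf--Schenker inequality \cite{GS}, and the gluing of independent copies with uniform density comes from \cite{LLS}. That curvature is screened by dislocations is well known in physics \cite{BNT}, as is their description by zeros of random complex fields \cite{BD}. Lemma \ref{local} adapts the uniqueness argument of \cite{CE} (see also \cite{BRR}). Proposition \ref{rigid} is in the spirit of geometric rigidity \cite{FJM,MSZ}, although it does not use these results.

For $d\ne8,24$ we do not decide \eqref{conj1} in the range $d+\frac45\le s<d+2$. The exponent $\frac45$ comes from balancing the cost of the cuts against the strain inside the cells. We can go past it only when the ground state is known to be a lattice.

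\section{Renormalized energies of point processes}\label{s:ren}

Throughout, $s=d+\s$ with $0\le\s<2$. Let $S_R\subset\R^{d+1}$ be the sphere of radius $R$, and set $S_\infty:=\R^d$. Distances and balls are Euclidean. When $R<+\infty$ we write $N:=|S_R|$, so that $N$ points on $S_R$ have density one. We identify locally finite sets with their counting measures. The constants $c,C>0$ may change from line to line and do not depend on $R$.

The distance from a fixed point of $S_R$ is distributed according to
\[
\ud\theta_R:=d\omega_d\,r^{d-1}\Big(1-\frac{r^2}{4R^2}\Big)^{\frac d2-1}\chi_{(0,2R)}(r)\ud r\,.
\]
Consequently
\begin{equation}\label{aR}
a_R(t):=\int e^{-tr^2}\ud\theta_R\qquad\text{satisfies}\qquad0\le(\pi/t)^{d/2}-a_R(t)\le Ct^{-\frac d2-1}R^{-2}.
\end{equation}
We split the Riesz kernel as $\Gamma(s/2)r^{-s}=k_s(r)+K_s(r)$, where
\[
k_s(r):=\int_1^{\infty}e^{-tr^2}t^{\frac s2-1}\ud t\,,\qquad K_s(r):=\int_0^1e^{-tr^2}t^{\frac s2-1}\ud t\,.
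\]
The core $k_s$ has Gaussian decay. The tail $K_s$ is smooth and positive definite, and $K_s(0)=2/s$.

\begin{definition}
A \emph{homogeneous process} on $S_R$, $R\le+\infty$, is a random locally finite set $\mu$ of intensity one whose law is invariant under all isometries. Its \emph{pair measure} $\gamma$ is defined by
\[
\Ex\sum_{x\ne y\in\mu}\chi_B(x)h(|x-y|)=|B|\int h\ud\gamma\,,
\]
and its \emph{covariance} is $\beta:=\delta_0+\gamma-\theta_R$. Its \emph{renormalized energy} is
\[
F_s(\mu):=\int k_s\ud\gamma+\int_0^1D_t\,t^{\frac s2-1}\ud t\,,\qquad D_t:=\int e^{-tr^2}\ud\beta\,.
\]
We denote by $f_R(s)$ the infimum of $F_s$ over all homogeneous processes on $S_R$.
\end{definition}

Since $\beta$ is the covariance of $\mu-\mathrm dx$, we have $\int h\ud\beta\ge0$ for every continuous positive definite kernel $h(|x-y|)$ with Gaussian decay. In particular $D_t\ge0$, so both terms of $F_s$ are non-negative. Covering $S_R$ by sets of diameter one, and using $2n_in_j\le n_i^2+n_j^2$ for the numbers of points in them, we get
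\begin{equation}\label{apriori}
\int_{[0,1]}r^{-s}\ud\gamma\le CF_s(\mu)\,,\qquad\gamma([0,r])\le C(1+F_s(\mu))\,r^d\quad\text{for }r\ge1\,.
\end{equation}

An $N$-point subset of $S_R$, or a lattice $\Lambda\subset\R^d$ of covolume one, becomes a homogeneous process after a uniformly random isometry. We set
\[
\vartheta_\Lambda(t):=\sum_{v\in\Lambda}e^{-t|v|^2},\qquad\zeta_\Lambda(s):=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}.
\]
By Poisson summation, $D_t(\Lambda)=\vartheta_\Lambda(t)-(\pi/t)^{d/2}\le Ce^{-c/t}$ for $t\le1$. Hence $f_\infty$ is bounded on $[d,d+2)$.

If $R<+\infty$ or $\s>0$, the definitions give
\begin{equation}\label{FvsE}
F_s(\mu)=\Gamma(s/2)\int r^{-s}\ud\gamma+\frac2s-\int K_s\ud\theta_R\,.
\end{equation}
For $y\in\R$ and $\s\ne0$ we define
\[
c_s(y):=\frac1{\Gamma(s/2)}\Big(y-\frac2s+\frac{2\pi^{d/2}}\s\Big),\qquad
\Phi_s(N,y):=\frac{c_s(y)}{|\Sp^d|^{s/d}}N^{1+s/d}+V_sN^2.
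\]
Let $\s>0$. By \eqref{FvsE}, $c_s(F_s(\mu))=\int r^{-s}\ud\gamma$ for processes on $\R^d$. Therefore $c_s(F_s(\Lambda))=\zeta_\Lambda(s)$. Moreover $c_s(f_\infty(s))>0$, because $\int e^{-tr^2}\ud\gamma\ge(\pi/t)^{d/2}-1$.

At $s=d$ the residues of $c_s(y)$ and $V_s$ are $d\omega_d$ and $-d\omega_d/|\Sp^d|$. So $\Phi_s$ extends by continuity, with
\begin{equation}\label{Phid}
\Phi_d(N,y)=\frac{\omega_d}{|\Sp^d|}N^2\log N+N^2\lim_{s\to d}\Big(V_s+\frac{c_s(y)}{|\Sp^d|^{s/d}}\Big).
\end{equation}

\begin{lemma}\label{identity}
Let $1\le R<+\infty$. Then
\begin{equation}\label{Ktheta}
\int K_s\ud\theta_R=\Gamma(s/2)NR^{-s}V_s+\frac{2\pi^{d/2}}\s+O(R^{-2})\,,
\end{equation}
the right-hand side being extended by continuity to $\s=0$. For every homogeneous process $\mu$ on $S_R$ and every $y\in\R$,
\begin{equation}\label{master}
\Ex\,E_s(\mu/R)=\Phi_s(N,y)+\frac{N^2R^\s}{|\Sp^d|\Gamma(s/2)}\big(F_s(\mu)-y+O(R^{-2})\big).
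\end{equation}
\end{lemma}

\begin{proof}
For exponents $0<s<d$ we have $\int r^{-s}\ud\theta_R=NR^{-s}V_s$. Hence \eqref{Ktheta} holds, with remainder $\int_1^\infty((\pi/t)^{d/2}-a_R(t))t^{s/2-1}\ud t$. By \eqref{aR} this remainder is $O(R^{-2})$ and is holomorphic for $\operatorname{Re}s<d+2$, so the identity persists by analytic continuation. Formula \eqref{master} follows from \eqref{FvsE}, since $\Ex E_s(\mu/R)=NR^s\int r^{-s}\ud\gamma$.
\end{proof}

In view of \eqref{master}, we have to determine the renormalized energy of minimizers up to $o(R^{-\s})$.

\section{Localization on a cell}\label{s:loc}

In this section we show that restricting a process to a cell raises its renormalized energy by at most a surface term, up to a logarithm. The main point is that the tail interaction which is cut away has a sign.

\begin{lemma}\label{GS}
Let $R\le+\infty$, and let $\mu$ be a homogeneous process on $S_R$ with $F_s(\mu)<+\infty$. Let $\tau(|x-y|)$ be a continuous, compactly supported, positive definite kernel on $S_R$, with $\tau(0)=1$ and $1-\tau(r)\le\ep r^2$. Then
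\[
\int K_s\tau\ud\beta\le\int_0^1D_t\,t^{\frac s2-1}\ud t+\ep\int e^{-r^2}\ud(\delta_0+\gamma)\,.
\]
\end{lemma}

\begin{proof}
We claim that $h:=(1-\tau)/r^2$ is positive definite. By the theorems of Schoenberg and Bochner, $\tau$ is an average of the zonal functions recalled in the Appendix.

On the sphere these are $P_n(u)$, with $r^2=2R^2(1-u)$. By the Christoffel--Darboux formula, $(P_j(u)-P_{j+1}(u))/(1-u)$ is a positive combination of $P_0,\dots,P_j$. Summing over $j<n$, we see that $(1-P_n)/r^2$ is positive definite.

On $\R^d$ the zonal functions are dilations of $\Omega_d$, and
\[
\frac{1-\Omega_d(r)}{r^2}=\frac1d\int_0^1u\,\Omega_{d+2}(ur)\ud u
\]
is positive definite. In both cases the values at $r=0$ have average at most $\ep$, by Fatou's lemma. Hence $h$ is continuous and positive definite, with $0\le h\le\ep$.

An integration by parts gives $r^2K_s=G-e^{-r^2}$, where
\[
G(r):=\Big(\frac s2-1\Big)\int_0^1e^{-tr^2}t^{\frac s2-2}\ud t\quad\text{if }s>2\,,\qquad G:=1\quad\text{if }s=2\,.
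\]
Thus $K_s(1-\tau)=Gh-e^{-r^2}h$, and $Gh$ is positive definite. Multiplying by $e^{-\eta r^2}$, with $\eta>0$, and integrating against $\beta$, we obtain
\[
\int K_s\tau\,e^{-\eta r^2}\ud\beta\le\int_0^1D_{t+\eta}\,t^{\frac s2-1}\ud t+\ep\int e^{-r^2}\ud(\delta_0+\gamma)\,.
\]
Since $s\ge2$, the first term on the right is at most $\int_\eta^{1+\eta}D_t\,t^{s/2-1}\ud t$. We conclude by letting $\eta\to0^+$.
\end{proof}

\begin{definition}
Given a constant $C_0$, a \emph{cell of size $L$} is an open set $P\subset S_R$ with diameter at most $C_0L$, such that
\[
|\{x\in P:\dist(x,S_R\setminus P)<r\}|\le C_0|P|\,r/L\qquad\text{for all }r>0\,.
\]
For a finite set $X\subset\overline P$ we put
\[
\F_s(X,P):=\Gamma(s/2)E_s(X)+\frac2s|P|-\int_P\int_PK_s(|x-y|)\ud y\ud x\,.
\]
\end{definition}

\begin{proposition}\label{cell}
Let $P$ be a cell of size $L$, with $L$ large, and let $\mu$ be a homogeneous process with $F_s(\mu)\le C_0$. Then
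\[
\Ex\,\F_s(\mu\cap P,P)\le|P|\Big(F_s(\mu)+C\,\frac{\log L}L\Big).
\]
\end{proposition}

\begin{proof}
For a function $\psi$, let $\tau_\psi(r)$ be the integral in $x$ of the mean of $\psi(x)\psi(y)$ over $y\in\partial B_r(x)$, divided by $\int\psi^2$. The kernel $\tau_\psi$ is positive definite. Setting $\tau:=\tau_{\chi_P}\le1$, we have
\[
\frac1{|P|}\Ex\,\F_s(\mu\cap P,P)=\int k_s\tau\ud\gamma+\int K_s\tau\ud\beta\,.
\]
Let $\psi:=\min\{1,\dist(\cdot,S_R\setminus P)\}$. Both $\tau$ and $\tau_\psi$ vanish for $r>C_0L$, and $|\tau-\tau_\psi|\le C/L$. By \eqref{apriori} and $K_s\le C(1+r)^{-d}$, replacing $\tau$ by $\tau_\psi$ in the last integral costs at most $C\log L/L$.

The quantity $1-\tau_\psi(r)$ is the normalized mean of $\frac12(\psi(x)-\psi(y))^2$. Hence
\[
1-\tau_\psi(r)\le C\min\{r,1\}^2\,\frac{1+r}L\le\frac{Cr^2}L\,,
\]
and Lemma \ref{GS} applies with $\ep=C/L$.
\end{proof}

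\section{Convergence of $f_R$ as $R\to+\infty$}\label{s:conv}

Here we compare the sphere with flat space, by transplanting independent copies of a process from one to the other.

\begin{proposition}\label{rate}
Let $0\le\s<1$. For $R$ large,
\[
|f_R(s)-f_\infty(s)|\le C\big(R^{-4/5}\log R+R^{-(2+4\s)/5}\big),
\]
with $C$ uniform for $\s$ in compact subsets of $[0,1)$.
\end{proposition}

\begin{proof}
Let $\{M,M'\}=\{S_R,\R^d\}$, and let $\mu$ be a homogeneous process on $M$ with $F_s(\mu)\le C_0$. Let $L$ be large and $\ell:=L/R$ small. We shall build a homogeneous process $\mu'$ on $M'$ with
\begin{equation}\label{transplant}
F_s(\mu')\le F_s(\mu)+C\Big(\frac{\log L}L+\ell^4\log L+\ell^2L^{-\s}\Big).
\end{equation}
The statement follows with $L=R^{4/5}$. We take first $M=\R^d$, which also shows that $f_R(s)$ is bounded, and then $M=S_R$.

\emph{Step 1: gluing.} We partition $M'$, up to a null set, into cells $Q_j$ of size $L$ and volume comparable to $L^d$. On $\R^d$ we use congruent cubes. On $S_R$ we use the radial projections of a grid on the faces of a cube.

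Let $T_j:M\to M'$ be the radial volume-preserving chart between $\R^d$ and $S_R$, or its inverse, centered at a point of $Q_j$. The set $P^j:=T_j^{-1}(Q_j)$ is again a cell of size $L$. We take independent copies $\mu_j$ of $\mu$ and set $X_j:=T_j(\mu_j\cap P^j)$. The process $\mu'$ is the image of $\bigcup_jX_j$ under a uniformly random isometry, taken modulo the periods of the grid if $M'=\R^d$.

Each $X_j$ has intensity $\chi_{Q_j}$. By independence, different cells do not contribute to the covariance of $\mu'$. Therefore $F_s(\mu')$ is the volume-weighted average of
\[
\frac1{|Q_j|}\Big(\Ex\,\F_s(X_j,Q_j)+\int_{Q_j}\int_{M'\setminus Q_j}k_s(|x-y|)\ud y\ud x\Big).
\]
The double integral is a truncated fractional perimeter. Since $\s<1$, it is at most
\[
C\,\frac{|Q_j|}L\int_0^\infty k_s(r)\,r^d\ud r\le C\,\frac{|Q_j|}L\,.
\]

\emph{Step 2: distortion.} We drop the index $j$. On the ball of radius $CL$ about the center of the chart, the metric pulled back by $T$ differs from that of $M$ by $O(\ell^2)$, with gradient $O(\ell^2/L)$. The two metrics have the same determinant, so their difference has trace $O(\ell^4)$.

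Let $x,y\in P$ and $r:=|x-y|$, and let $\omega$ be the initial direction of the geodesic from $x$ to $y$. Geodesic and chordal distances agree up to a factor $1+O(r^2/R^2)$. Hence
\[
|Tx-Ty|=r\big(1+\langle B(x)\omega,\omega\rangle+O(\ell^4+\ell^2r/L)\big),
\]
where $B(x)$ is a symmetric matrix with $|B|\le C\ell^2$ and $\operatorname{tr}B=0$.

Let $(h,\bar h)$ be either $(r^{-s},r^{-s})$ or $(K_s,(1+r)^{-s})$. Then $r|h'|+r^2|h''|\le C\bar h$, so
\[
h(|Tx-Ty|)-h(r)=rh'(r)\langle B(x)\omega,\omega\rangle+O\big(\bar h(r)(\ell^4+\ell^2r/L)\big).
\]
Given $x$ and $r$, the direction $\omega$ is uniformly distributed, both for pairs of points of $\mu$ and for the volume measure. Thus the linear term averages to zero whenever $\partial B_r(x)\subset P$. This fails only for a fraction $Cr/L$ of the points $x\in P$. Using \eqref{apriori}, we deduce
\begin{align*}
\frac{|\Ex\F_s(X,Q)-\Ex\F_s(\mu\cap P,P)|}{|P|}
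&\le C\int_0^{CL}\Big(\ell^4+\ell^2\frac rL\Big)\Big(\frac{\mathrm d\gamma}{r^s}+\frac{r^{d-1}\ud r}{(1+r)^s}\Big)\\
&\le C(\ell^4\log L+\ell^2L^{-\s})\,.
\end{align*}
Together with Step 1 and Proposition \ref{cell}, this proves \eqref{transplant}.
\end{proof}

\begin{remark}\label{finiterange}
Estimate \eqref{transplant} also holds for $M=M'=\R^d$, with $\ell=0$. In all cases, by independence, the number of points of $\mu'$ in a sphere or a dilated smooth domain of large volume $N$ has variance at most $C_LN$.
\end{remark}

\section{The second-order term}\label{s:second}

The processes built above have the right number of points only on average. We first remove this defect for $\s>0$, and then prove the expansions.

In this section $\Omega\subset\R^d$ is a bounded open set with smooth boundary and $|\Omega|=1$. We denote by $\E_s(\Omega,N)$ the minimal energy of $N$ points in $\overline\Omega$. We use the following facts from \cite{KS,HS}, valid both on $\Sp^d$ and on $\overline\Omega$. For $s\ge d$, minimizers are asymptotically uniformly distributed, and their energy is $O(N^{1+s/d}\log N)$. For $s>d$, their mutual distances are at least $cN^{-1/d}$.

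\begin{lemma}\label{count}
Let $0<\s<1$, and let $\E(n)$ be either $\E_s(n)$ or $\E_s(\Omega,n)$. Let $\Phi(n)=an^{1+s/d}+bn^2$ with $a>0$. Assume that
\begin{itemize}
\item[(a)] $\E(n)\ge\Phi(n)-o(n^2)$;
\item[(b)] for every $N$ there is a random configuration $X$ with
\[
\Ex\,\#X=N+o(N^{1-\s/d})\,,\qquad\Ex\,E_s(X)\le\Phi(N)+o(N^2)\,.
\]
\end{itemize}
Then $\E(N)=\Phi(N)+o(N^2)$.
\end{lemma}

\begin{proof}
Set $\Delta:=\E-\Phi$. For $N$ large and all $n\ge0$,
\[
\Phi(n)-\Phi(N)-\Phi'(N)(n-N)\ge cN^{\s/d}(n-N)^2.
\]
By (b), some value $n=n(N)$ of $\#X$ satisfies $\Delta(n)+cN^{\s/d}(n-N)^2\le o(N^2)$. By (a), both summands are $o(N^2)$. We apply this at $N\pm m$, with $m:=\max_{N/2\le N'\le2N}|n(N')-N'|$. We find $n_-\le N\le n_+$ such that
\begin{equation}\label{npm}
\Delta(n_\pm)=o(N^2)\,,\qquad N^{\s/d}(n_+-n_-)^2=o(N^2)\,.
\end{equation}

Let $X^\pm$ be minimizers with $n_\pm$ points. Let $U$ be a spherical cap, or a half-space in the case of $\Omega$, growing in a generic direction. The cardinality of
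\[
Y:=(X^+\cap U)\cup(X^-\setminus U)
\]
goes from $n_-$ to $n_+$ by unit steps, so we can stop when $\#Y=N$. The set $Y':=(X^-\cap U)\cup(X^+\setminus U)$ then has $N':=n_++n_--N$ points.

We delete from all these sets the $O(N^{1-1/d})$ points within distance $N^{-1/d}$ of $\partial U$, keeping the same names. With $\lambda:=X^+-X^-$, we have
\[
E_s(Y)+E_s(Y')-E_s(X^+)-E_s(X^-)=-2\int_U\int_{U^c}\frac{\mathrm d\lambda(y)\ud\lambda(x)}{|x-y|^s}\,.
\]
We split the kernel by a continuous cutoff at distance $\delta$. By separation, the short-range part is bounded by $CN^2$ times the fractional perimeter of $U$ in a fixed ball, truncated at distance $C\delta$. This is at most $CN^2\delta^{1-\s}$. For fixed $\delta$ the long-range part is $o(N^2)$, uniformly in $U$, by equidistribution. So the right-hand side is $o(N^2)$.

A point can be added to any set of at most $2N$ points at cost $CN^{s/d}$. To see this, average the potential over the complement of the balls of radius $cN^{-1/d}$ about the points. Restoring the cardinalities $N$ and $N'$ therefore costs $O(N^{1+(s-1)/d})=o(N^2)$. Thus
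\[
\E(N)+\E(N')\le\E(n_+)+\E(n_-)+o(N^2)\,.
\]
Since $\Phi''=O(N^{\s/d})$ on $[n_-,n_+]$, \eqref{npm} gives $\Delta(N)+\Delta(N')\le o(N^2)$. We conclude by (a).
\end{proof}

\begin{theorem}[Spheres]\label{sphere}
Let $d\ge2$. The expansion \eqref{conj1} holds for $d<s<d+\frac45$. Moreover, the limit defining $C_{d,d}$ exists and is finite, and \eqref{conj2} holds.
\end{theorem}

\begin{proof}
For $0\le\s<\frac45$ the error in Proposition \ref{rate} is $o(R^{-\s})$. By \eqref{master},
\begin{equation}\label{lower}
\E_s(N)\ge\Phi_s(N,f_\infty(s))-o(N^2)\,.
\end{equation}

\emph{Case $\s>0$.} By \eqref{master}, an almost minimizer for $f_R(s)$ satisfies assumption (b) of Lemma \ref{count}. So equality holds in \eqref{lower}. Comparing leading terms we get $C_{s,d}=c_s(f_\infty(s))$, and \eqref{conj1} follows.

\emph{Case $\s=0$.} Fix $L$ large and a process $\mu$ on $\R^d$ with $F_d(\mu)\le f_\infty(d)+1/L$. We transplant it to the sphere of volume $N':=N+N^{3/4}$. By Remark \ref{finiterange} and Chebyshev's inequality, $\mu'$ has at least $N$ points with probability $1-O(N^{-1/2})$. Since $\E_d$ is non-decreasing, \eqref{master} and \eqref{transplant} yield
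\[
\big(1-O(N^{-1/2})\big)\,\E_d(N)\le\Phi_d(N',f_\infty(d))+N^2\Big(C\frac{\log L}L+o(1)\Big).
\]
Letting $N\to+\infty$ and then $L\to+\infty$, we get equality in \eqref{lower}.

By \eqref{Phid}, it remains to check that $f_\infty$ is right-continuous at $d$. Proposition \ref{rate} gives $|f_R-f_\infty|\le\ep_R\to0$ on $[d,d+\frac12]$. Let $X_N\subset S_R$ minimize $E_d$. Then
\[
\limsup_{s\to d^+}f_\infty(s)\le\lim_{s\to d^+}F_s(X_N)+\ep_R=F_d(X_N)+\ep_R\,,
\]
and we have just proved that $F_d(X_N)\to f_\infty(d)$. On the other hand, $r^{-s}\ge(2R)^{-\s}r^{-d}$ on $S_R$, so \eqref{FvsE} gives $\liminf_{s\to d^+}f_R(s)\ge f_R(d)$. Hence $\liminf_{s\to d^+}f_\infty(s)\ge f_\infty(d)-2\ep_R$.
\end{proof}

In the absence of curvature the restriction $\s<\frac45$ disappears.

\begin{theorem}[Euclidean domains]\label{domain}
Let $d\ge2$. For $0<\s<1$,
\[
\E_s(\Omega,N)=C_{s,d}N^{1+s/d}-H^\s(\Omega)N^2+o(N^2)\,.
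\]
Moreover, setting $C_*:=\lim_{s\to d^+}\big(C_{s,d}-\frac{d\omega_d}{s-d}\big)$,
\[
\E_d(\Omega,N)=\omega_dN^2\log N+\big(C_*-\hh^0(\Omega)\big)N^2+o(N^2)\,.
\]
\end{theorem}

\begin{proof}
In this proof $R:=N^{1/d}$ and $P:=R\Omega$. Splitting at $|x-y|=1$, we find
\[
\int_P\int_PK_s=b_sN-\Gamma(s/2)\hh^\s(P)+O(R^{d-1})\,,\qquad b_s:=\int_{B_1}K_s-\int_{\R^d\setminus B_1}k_s\,.
\]
The constant $b_s$ is continuous in $s$, and equals $(2\pi^{d/2}-\Gamma(s/2)d\omega_d)/\s$ for $\s>0$. By scaling,
\[
H^\s(P)=R^{d-\s}H^\s(\Omega)\,,\qquad\hh^0(P)=N\big(\hh^0(\Omega)-\omega_d\log N\big).
\]
Since $f_\infty$ is right-continuous at $d$, both formulas in the statement reduce to
\begin{equation}\label{flatgoal}
\min_{\#X=N}\F_s(X,P)=N\big(f_\infty(s)+o(R^{-\s})\big).
\end{equation}

For $\s=0$, the upper bound in \eqref{flatgoal} follows from Proposition \ref{cell} and Remark \ref{finiterange}, by the Chebyshev argument used above. For $\s>0$, it follows from Proposition \ref{cell} and Lemma \ref{count} once the lower bound is known. So it remains to prove the lower bound.

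Let $X$ be a minimizer and $\varrho:=\dist(\cdot,\R^d\setminus P)$. Moving the points by the flow of a smooth inward vector field, we can assume that $\varrho\ge1$ on $X$. This changes $E_s(X)$ by a factor $1+O(1/R)$, which is negligible. Set $\nu:=X-\chi_P\ud x$ and $\langle\nu,\nu'\rangle:=\iint K_s\ud\nu\ud\nu'$. Since $\nu$ has total mass zero,
\begin{equation}\label{flatsplit}
\F_s(X,P)=\sum_{x\ne y\in X}k_s(|x-y|)+\langle\nu,\nu\rangle-2\int W\ud\nu\,,
\end{equation}
where $W(x):=\int_{B_{C_1R}(x)\setminus P}K_s(|x-y|)\ud y$ and $C_1>\operatorname{diam}\Omega$.

We claim that $\int W\ud\nu=o(NR^{-\s})$. The functions $R^\s W(R\,\cdot)$ converge locally uniformly in $\Omega$. By equidistribution, it is enough to estimate the contribution of the layer $\{\varrho<\delta R\}$.

If $\s>0$, then $W\le C(1+\varrho)^{-\s}$, and by separation the layer contributes at most $CNR^{-\s}\delta^{1-\s}$. If $\s=0$, then $W\le C\log(CR/(1+\varrho))$. The Cauchy--Schwarz inequality over unit cubes gives $|\int W\ud\nu|^2\le CN(N+\sum k_s)$. By \eqref{flatsplit} and the upper bound, $\sum k_s\le CN$. The same inequality then bounds the contribution of the layer by $CN\delta^{1/2}|\log\delta|$. The claim is proved.

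Now let $Q$ be a cube of side $CR$ whose concentric half contains $P$. Set $P':=Q\setminus\overline P$, and let $\mu$ satisfy $F_s(\mu)\le f_\infty(s)+1/R$. We tile $\R^d$ with independent translated copies of $X\cup(\mu\cap P')$ and apply a random isometry. The resulting process $\mu'$ is homogeneous. Denoting by $\nu_j$, $j\in\Z^d$, the translates of $\nu$, we have
\[
|Q|F_s(\mu')=\sum_{x\ne y\in X}k_s(|x-y|)+\langle\nu,\nu\rangle+\Ex\F_s(\mu\cap P',P')+\sum_{j\ne0}\langle\nu,\nu_j\rangle+I\,,
\]
where $I$ is the expected $k_s$-interaction between different pieces.

We have $I\le CR^{d-1}+C\sum_{x\in X}e^{-\varrho(x)^2/2}$. This is $o(NR^{-\s})$, by separation if $\s>0$ and by equidistribution if $\s=0$. Each term $\langle\nu,\nu_j\rangle$ with $j\neq0$ is $o(NR^{-\s})$ by equidistribution. It is also bounded by $CNR^{-\s}|j|^{-s-2}$, because $\nu$ has mass zero, so the whole sum is $o(NR^{-\s})$. Since $F_s(\mu')\ge f_\infty(s)$, Proposition \ref{cell} for $P'$ and \eqref{flatsplit} give the lower bound in \eqref{flatgoal}.
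\end{proof}

\section{Lattices with dislocations}\label{s:disl}

A lattice can be placed on the sphere at a lower cost than in Proposition \ref{rate}, because it can be bent by dislocations instead of being cut. We let the dislocations be the zeros of random complex fields.

\begin{proposition}\label{disl}
Let $0<\s<2$ and $\ep>0$, and let $\Lambda\subset\R^d$ be a lattice of covolume one. For $R$ large there is a random finite set $X\subset S_R$ such that
\[
\Ex\,\#X=N\big(1+O(R^{\ep-1})\big)\,,\qquad\Ex\,E_s(X)\le N\big(\zeta_\Lambda(s)+NR^{-s}V_s+CR^{\ep-1}\big).
\]
\end{proposition}

\begin{proof}
We work separately in two opposite hemispheres. Each is identified with $B_R\subset\R^d$ by stereographic projection. The conformal factor is $m(x):=2/(1+|x|^2/R^2)$, and the chordal distance is $\sqrt{m(x)m(y)}\,|x-y|$.

\emph{Step 1: a random phase.} Let $L:=\sqrt R$, and let $Z$ be a uniformly random translate of $L\Z^d$. Let $\chi\in C_c^\infty(\R^d)$ be real, even and equal to $1$ on $[-1,1]^d$, and set $\chi_z(x):=\chi((x-z)/L)$. Let $b_1,\dots,b_d$ be a basis of the dual lattice of $\Lambda$. Taking independent coefficients $\xi_{j,z}$, uniformly distributed in the unit disc of $\mathbb C$, we define
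\[
\psi_j(x):=\sum_{z\in Z}\xi_{j,z}\,\chi_z(x)\,e^{2\pi i\,m(z)\,b_j\cdot x},\qquad\eta(x):=\frac1{L\min_j|\psi_j(x)|}\ge\frac cL\,.
\]
Where $\eta<+\infty$, we define $u(x)\in\R^d/\Lambda$ by $e^{2\pi i\,b_j\cdot u}=\psi_j/|\psi_j|$ for all $j$, and we set $A:=Du/m$.

On $B_L(x_0)$ the function $e^{-2\pi i\,m(x_0)b_j\cdot x}\psi_j(x)$ has $k$-th derivatives $O(L^{-k})$, because $|\nabla m|\le C/L^2$. Therefore
\begin{equation}\label{ubounds}
1/\eta\ \text{ is $C$-Lipschitz},\qquad|A-I|\le C\eta\,,\qquad|D^2u|\le C\eta^2.
\end{equation}
At least one $\chi_z(x)$ equals $1$, so $\Pr(|\psi_j(x)|<\tau)\le\tau^2$. Hence, for $0<\tau\le1$,
\begin{equation}\label{tails}
\Pr(\eta>\tau)\le\frac C{R\tau^2}\,,\qquad\Ex[\eta\,\chi_{\{\eta>\tau\}}]\le\frac C{R\tau}\,,\qquad\Ex[\eta^2\chi_{\{\eta\le1\}}]\le C\frac{\log R}R\,.
\end{equation}

We claim that
\begin{equation}\label{meanA}
\Ex\,A(x)=I+O(1/R)\,.
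\end{equation}
For fixed $x$ and $j$, the variables $\xi_z':=\xi_{j,z}e^{2\pi i\,m(z)b_j\cdot x}$ are again independent and uniform in the disc. We have
\[
\nabla(b_j\cdot u)=m(x)b_j+\operatorname{Re}\frac{\sum\xi'_z\chi_z\,(m(z)-m(x))}{\sum\xi_z'\chi_z}\,b_j+\frac1{2\pi}\operatorname{Im}\frac{\sum\xi_z'\nabla\chi_z}{\sum\xi_z'\chi_z}\,.
\]
The last term is odd under complex conjugation, so it has mean zero. In the middle term we replace $m(z)-m(x)$ by $\nabla m(x)\cdot(z-x)$. The expected error is $O(L^2/R^2)$, since $\Ex|\psi_j|^{-1}\le C$. The resulting term is odd under $z\mapsto2x-z$, which preserves the law of $Z$. This proves \eqref{meanA}.

\emph{Step 2: the configuration.} Let $\rho:=R^{\ep'}$, with $\ep'>0$ small. Below, the exponents in $\rho^C$ depend only on $d$ and $s$. With $a$ independent and uniform in $\R^d/\Lambda$, we set in each hemisphere
\[
X:=\{x\in B_{R-1}:\ \eta(x)\le\rho^{-2},\ u(x)=a\}\,.
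\]
By the area formula, averaging in $a$ turns sums over $X$ into integrals over $\{\eta\le\rho^{-2}\}\cap B_{R-1}$, with density $\det A$ with respect to the volume of $S_R$.

Let $x\in X$. By \eqref{ubounds}, on $B_{C\rho}(x)$ we have $\eta\le2\eta(x)$, and $u$ lifts to a diffeomorphism with
\[
u(y)-u(x)=m(x)A(x)(y-x)+O\big(\eta(x)^2|y-x|^2\big).
\]
In particular, the mutual distances in $X$ are bounded below by a constant.

We call $x$ \emph{interior} if $\eta(x)\le\rho^{-2}/2$ and $|x|\le R-C\rho$. In this case each $v\in\Lambda\cap B_{2\rho}$ corresponds to a point of $X$, at chordal distance $|A(x)^{-1}v|+O(\rho^2\eta(x)^2)$ from $x$. These include all points of $X$ within distance $\rho$ of $x$. Thus, for $\rho^{-1}\le t\le\rho$, and with chordal distances from now on,
\[
\det A(x)\sum_{y\in X}e^{-t|x-y|^2}=\vartheta_\Lambda(t)+\mathcal L_t(A(x)-I)+O(\rho^C\eta(x)^2)\,,
\]
where $\mathcal L_t$ is a deterministic linear form of norm $O(\rho^C)$. By \eqref{tails}, the expected number of non-interior points is $O(N\rho^4/R)$. Using \eqref{tails} and \eqref{meanA}, we obtain
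\begin{equation}\label{gauss}
\frac{\Ex\,\#X}N=1+O\Big(\frac{\rho^C}R\Big),\qquad\frac1N\,\Ex\sum_{x,y\in X}e^{-t|x-y|^2}=\vartheta_\Lambda(t)+O\Big(\frac{\rho^C}R\Big)
\end{equation}
for $\rho^{-1}\le t\le\rho$.

\emph{Step 3: the remaining scales.} Let $\nu:=X-\mathrm dx$ and
\[
q(t):=\iint e^{-t|x-y|^2}\ud\nu\ud\nu=\sum_{x,y\in X}e^{-t|x-y|^2}-(2\#X-N)\,a_R(t)\,.
\]
By \eqref{gauss}, \eqref{aR} and Poisson summation, $\Ex\,q(1/\rho)\le CN\rho^C/R$. By Lemma \ref{monotone}, $q/a_R$ is non-decreasing. Hence $\Ex\,q(t)\le CNa_R(t)\rho^C/R$ for $t\le1/\rho$. Since $\vartheta_\Lambda(t)\ge(\pi/t)^{d/2}$, we get for all $t\le\rho$
\[
\frac1N\Ex\sum_{x\ne y}e^{-t|x-y|^2}\le\vartheta_\Lambda(t)-1+\big(a_R(t)-(\pi/t)^{d/2}\big)\chi_{(0,1)}(t)+C\frac{\rho^C}R(1+t^{-d/2})\,.
\]
For $t>\rho$ the left-hand side is at most $Ce^{-ct}$, by separation. We conclude by integrating against $t^{s/2-1}\ud t$ and using \eqref{Ktheta}.
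\end{proof}

\section{The exact threshold in dimensions $8$ and $24$}\label{s:sharp}

In this section $(d,n_0)$ is $(8,1)$ or $(24,2)$, and $\Lambda$ is the $E_8$ lattice or the Leech lattice, respectively. We set $\mathcal D:=\{2n:n\ge n_0\}$, and call \emph{nodes} the square roots of its elements. The lattice $\Lambda$ is self-dual, and the lengths of its nonzero vectors are nodes. We write $\hat h(\xi):=\int h(x)e^{-2\pi ix\cdot\xi}\ud x$. The \emph{data} of a radial function are its values and radial derivatives at the nodes.

We use the following result. Part (i) is \cite[Theorem 1.9]{CKMRV}, and part (ii) is the statement by which \cite[Theorem 1.4]{CKMRV} is proved.

\begin{theorem}[Cohn, Kumar, Miller, Radchenko, Viazovska]\label{ckmrv}
\textup{(i)} The map that sends $h$ to the data of $h$ and of $\hat h$ is an isomorphism from the radial Schwartz functions onto the quadruples of rapidly decreasing sequences.

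\textup{(ii)} For $t>0$, let $h_t$ have the same data as $e^{-t|x|^2}$, with $\hat h_t$ having zero data. Then $w_t:=e^{-t|x|^2}-h_t\ge0$ and $\hat h_t\ge0$.
\end{theorem}

By the open mapping theorem, $h_t$ depends continuously on $t$, and each of its Schwartz seminorms is $O((t+1/t)^C)$. We set
\[
w:=\int_1^2w_t\,t^{\frac s2-1}\ud t\,,\qquad h:=\int_1^2h_t\,t^{\frac s2-1}\ud t\,.
\]

\begin{lemma}\label{nondeg}
We have $\hat h(0)>0$. Moreover, for every $\rho>0$ there is $c_\rho>0$ such that $w(r)\ge c_\rho\dist(r^2,\mathcal D)^2$ for $0\le r\le2\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of radial Schwartz functions with zero data. It contains $w_t$ and $\hat h_t$, whose Fourier transforms have the data of Gaussians. By Theorem \ref{ckmrv}(i), a continuous functional on $\mathcal V$ has the form
\[
\varphi\mapsto\sum_n\big(\alpha_n\hat\varphi(\sqrt{2n})+\alpha_n'\hat\varphi'(\sqrt{2n})\big),
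\]
with polynomially bounded coefficients. Suppose that it vanishes on $\{w_t\}_{t\in[1,2]}$ or on $\{\hat h_t\}_{t\in[1,2]}$. Then $\sum_n(\alpha_n-2u\sqrt{2n}\,\alpha_n')e^{-2nu}=0$ for $u$ in an interval, and by analyticity for all $u>0$. Letting $u\to+\infty$, we see inductively that all the coefficients vanish.

Consider the functionals $\varphi\mapsto\varphi(r)$, where $r\ge0$ is not a node, and $\varphi\mapsto\varphi''(r)$, where $r$ is a node. They are nonzero on $\mathcal V$, and non-negative on the two families. So they are positive on $w$ and on $\hat h$, and the claim follows.
\end{proof}

We fix a radial Schwartz function $\phi\ge0$ with $\phi(0)>0$ and $\int\phi=1$, such that $\hat\phi$ is supported in a closed ball about the origin, of radius less than $1$, on which $\hat h>0$. For an $N$-point set $X\subset S_R$, with pair measure $\gamma$, we put $\nu:=X-\mathrm dx$ and $\phi*\nu(p):=\int\phi(|p-x|)\ud\nu(x)$. The \emph{defect} of $X$ is
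\[
\mathsf e(X):=R^{-2}+\int w\ud\gamma+\frac1N\int_{S_R}|\phi*\nu|^2\,.
\]

\begin{lemma}\label{LP}
If $F_s(X)\le F_s(\Lambda)+1$, then $F_s(X)-F_s(\Lambda)\ge c\,\mathsf e(X)-CR^{-4/3}$.
\end{lemma}

\begin{proof}
By Poisson summation, $\hat h_t(0)-h_t(0)=\vartheta_\Lambda(t)-1$. Hence
\[
\int e^{-tr^2}\ud\gamma-(\vartheta_\Lambda(t)-1)=\int w_t\ud\gamma+\int h_t\ud\beta+\Big(\int h_t\ud\theta_R-\hat h_t(0)\Big).
\]
The first term on the right is non-negative. By Lemma \ref{transfer} and \eqref{apriori}, the other two are at least $-C(t+1/t)^CR^{-3/2}$. We use this for $R^{-\ep}\le t\le R^\ep$, with $\ep>0$ small. For $t\le1$ we pass to $D_t(X)-D_t(\Lambda)$ by means of \eqref{aR}.

For the other values of $t$, the integrand of $F_s(X)$ is non-negative, and that of $F_s(\Lambda)$ is exponentially small. Retaining only the contribution of $t\in[1,2]$, we obtain
\[
F_s(X)-F_s(\Lambda)\ge\int w\ud\gamma+\int h\ud\beta-CR^{-4/3}.
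\]
Finally $\hat h\ge c\,\hat\phi^2$. So Lemma \ref{transfer}, applied to $h$ and to $\phi$, gives $\int h\ud\beta\ge\frac cN\int|\phi*\nu|^2-CR^{-3/2}$.
\end{proof}

Next we show that $X$ is close to $\Lambda$ wherever the defect is small. Fix $\rho_0\ge100$ so large that every ball of radius $\rho_0/4$ contains an affine basis of $\Lambda$. For $\rho\ge\rho_0$ and $z\in S_R$ we set
\[
e(z):=R^{-2}+\sum_{\substack{x\ne y\in X\\|x-y|\le2\rho}}\frac{\dist(|x-y|^2,\mathcal D)^2}{(1+|x-z|)^{d+1}}+\int_{B_\rho(z)}|\phi*\nu|^2\,.
\]

\begin{lemma}\label{local}
There exist $\rho\ge\rho_0$ and $\delta>0$ with the following property. If $e(z)\le\delta$, there are
\begin{itemize}
\item a map $J_z:\R^{d+1}\to\R^d$, given by the orthogonal projection on the tangent plane at $z$ followed by an isometry, and
\item an injective labeling $v_z:X\cap B_{\rho_0}(z)\to\Lambda$, whose image contains $\Lambda\cap B_{\rho_0-1}(J_zz)$,
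\end{itemize}
such that $|J_zx-v_z(x)|\le C\sqrt{e(z)}$. Moreover, $|v_z(x)-v_z(y)|^2$ is the element of $\mathcal D$ nearest to $|x-y|^2$ for all $x\ne y$.
\end{lemma}

\begin{proof}
Consider a sequence of configurations and points with $\rho\to+\infty$ and $e(z)\to0$, so that $R\to+\infty$. Pairs at distance at most $1$ satisfy $\dist(|x-y|^2,\mathcal D)\ge1$. So the number of points in $B_r(z)$ is bounded by a fixed polynomial in $r$. Up to a subsequence, the configurations seen from $z$ converge locally to a set $Y\subset\R^d$. All squared distances in $Y$ belong to $\mathcal D$, and $\phi*Y\equiv1$. In particular, $Y$ has density one.

After a translation, $0\in Y$. Then $Y$ generates an even lattice $\Lambda'$. Its covolume is at least $1$ by integrality, and at most $1$ by density. So $\Lambda'$ is unimodular, and $\phi*\Lambda'\equiv1$ by Poisson summation. Since $\phi\ge0$ and $\phi(0)>0$, we get $Y=\Lambda'$. An even unimodular lattice of rank $d$ with squared lengths in $\mathcal D$ is congruent to $\Lambda$ \cite{CS}.

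This proves the lemma with any prescribed small constant in place of $C\sqrt{e(z)}$. The last assertion then follows, and it gives
\[
\big||J_zx-J_zy|^2-|v_z(x)-v_z(y)|^2\big|\le C\sqrt{e(z)}\,.
\]
The labels contain an affine basis of $\Lambda$ of bounded diameter. Comparing Gram matrices, we obtain the claimed bound after composing $J_z$ with an isometry close to the identity.
\end{proof}

The orientation of the crystal is defined only up to the symmetries of $\Lambda$. The next proof avoids choosing it, by working with an invariant tensor.

\begin{proposition}\label{rigid}
For $R$ large, every $N$-point set $X\subset S_R$ satisfies $\mathsf e(X)\ge c/R$.
\end{proposition}

\begin{proof}
We write $\mathsf e:=\mathsf e(X)$, and we may assume $\mathsf e\le1/R$. Let $\mathcal Z\subset S_R$ be a maximal $1$-separated set. Let $\{\psi_z\}_{z\in\mathcal Z}$ be a smooth partition of unity with uniformly bounded derivatives, with $\psi_z$ compactly supported in $B_2(z)$. By Lemma \ref{nondeg},
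\begin{equation}\label{sume}
\sum_{z\in\mathcal Z}e(z)\le CN\mathsf e\,.
\end{equation}

\emph{Step 1: charts.} Let $z,z'\in\mathcal Z$ satisfy $|z-z'|\le4$ and $e(z),e(z')\le\delta$. On $X\cap B_{\rho_0/2}(z)$ the labelings $v_z$ and $v_{z'}$ have the same mutual distances. So $v_z=\iota_{zz'}v_{z'}$ for a unique isometry $\iota_{zz'}$ of $\R^d$. Since the labels contain an affine basis, $\iota_{zz'}$ preserves $\Lambda$. By uniqueness, these isometries satisfy the cocycle condition.

The affine map $J_z-\iota_{zz'}J_{z'}$ is $O(\sqrt{e(z)+e(z')})$ at the points of $X$ near $z$. The sphere is $O(1/R)$-close to its tangent plane in $C^2$, and $1/R\le\sqrt{e(z)}$. Hence the same bound holds in $C^2(B_2(z))$.

We call $z\in\mathcal Z$ \emph{regular} if $e(z')\le\delta$ for all $z'\in\mathcal Z$ with $|z-z'|\le4$. For such $z$ we define on $B_2(z)$
\[
u_z:=\sum_{z'}\psi_{z'}\,\iota_{zz'}J_{z'}\,.
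\]
Then $\|u_z-J_z\|_{C^2}^2\le C\sum_{|z'-z|\le4}e(z')$, and $u_z=\iota_{zz'}u_{z'}$ on overlaps.

Let $H(\xi):=\sum_v(v\cdot\xi)^m$, the sum being over the shortest nonzero vectors of $\Lambda$. We fix $m$ even and so large that $H$ is not a multiple of $|\xi|^m$, and regard $H$ as a constant symmetric $m$-tensor on $\R^d$. It is invariant under the symmetries of $\Lambda$. Denoting by $g$ the metric of $S_R$, the tensors
\[
T:=u_z^*H\,,\qquad\kappa:=u_z^*(\text{Euclidean metric})-g
\]
are therefore well defined on the union $U$ of the balls $B_2(z)$ with $z$ regular.

Let $\zeta$ be the sum of the $\psi_z$ with $z$ regular. We have $|\kappa|\le C\sqrt\delta$ and $|T|+|\nabla\zeta|\le C$. By \eqref{sume},
\begin{equation}\label{small}
\int_U\big(|\kappa|^2+|\nabla\kappa|^2+|\nabla T|^2\big)+|\{\zeta\ne1\}|\le CN\mathsf e\,.
\end{equation}

\emph{Step 2: $T$ is almost parallel.} The tensor $T$ is parallel for the flat metric $g+\kappa$. The Levi-Civita connection of this metric differs from $\nabla$ by
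\[
\tfrac12\big((g+\kappa)^{-1}\big)^{kl}(\nabla_i\kappa_{jl}+\nabla_j\kappa_{il}-\nabla_l\kappa_{ij})\,.
\]
Hence $\nabla T=\mathcal B(T,\nabla\kappa)+O(|\kappa||\nabla\kappa|)$, where $\mathcal B$ is a bilinear contraction built from $g$.

Let $W$ be a smooth $(m+1)$-tensor on $S_R$. In $\int\zeta\langle\mathcal B(T,\nabla\kappa),W\rangle$ we integrate by parts, moving the derivative away from $\kappa$. The terms in which it falls on $T$ or on $\zeta$ are controlled by \eqref{small}. We obtain
\begin{equation}\label{weak}
\Big|\int_{S_R}\langle\nabla(\zeta T),W\rangle\Big|\le CN\mathsf e\,\|W\|_{L^\infty}+C\sqrt{N\mathsf e}\,\|\nabla W\|_{L^2}\,.
\end{equation}

\emph{Step 3: conclusion.} The holonomy group of $S_R$ is $SO(d)$, so the parallel symmetric $m$-tensors are the multiples of $|\xi|^m$. Let $T_0$ be the $L^2$ projection of $\zeta T$ onto them, and solve $\nabla^*\nabla Y=\zeta T-T_0$. The right-hand side is bounded. By the $W^{2,p}$ estimates on $\Sp^d$, with $p>d$, and by scaling,
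\[
\|\nabla Y\|_{L^\infty}\le CR\,,\qquad\|\nabla^2Y\|_{L^2}\le C\sqrt N\,.
\]
Taking $W=\nabla Y$ in \eqref{weak}, we find
\[
\int_{S_R}|\zeta T-T_0|^2\le CN\big(R\,\mathsf e+\sqrt{\mathsf e}\big).
\]
At each point of $U$, the tensor $T$ is within $C\sqrt\delta$ of an isometric copy of $H$. Having chosen $\delta$ small, we thus have $|T-T_0|\ge c$ on $U$. By \eqref{small}, $|\{\zeta=1\}|\ge N/2$. Therefore $c\le R\,\mathsf e+R^{-1/2}$, and the claim follows.
\end{proof}

\begin{theorem}[Exact threshold]\label{sharp}
Let $d\in\{8,24\}$. For $d<s<d+2$ and $N$ large,
\begin{equation}\label{excess}
\E_s(N)\ge\frac{\zeta_\Lambda(s)}{|\Sp^d|^{s/d}}N^{1+s/d}+V_sN^2+c\,N^{1+(s-1)/d},
\end{equation}
with $c=c(s,d)>0$. The expansion \eqref{conj1} holds if and only if $s<d+1$. Moreover, \eqref{conj2} holds with
\[
C_{d,d}=\lim_{s\to d^+}\Big(V_s+\frac{\zeta_\Lambda(s)}{|\Sp^d|^{s/d}}\Big),
\]
and its remainder is at least $cN^{2-1/d}$ for $N$ large.
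\end{theorem}

\begin{proof}
Let $0\le\s<2$. By Lemma \ref{LP} and Proposition \ref{rigid}, $F_s(X)\ge F_s(\Lambda)+c/R$ for every $N$-point set $X\subset S_R$, if $R$ is large. By \eqref{master},
\[
\E_s(N)\ge\Phi_s(N,F_s(\Lambda))+cN^2R^{\s-1}.
\]
For $\s>0$ this is \eqref{excess}. Restricting $\Lambda$ to large cubes shows that $C_{s,d}\le\zeta_\Lambda(s)$ (see \cite{BHS}), so $C_{s,d}=\zeta_\Lambda(s)$. The assertions on $s=d$ now follow from Theorem \ref{sphere} and \eqref{Phid}.

If $\s\ge1$, the last term in \eqref{excess} is at least $cN^2$, and \eqref{conj1} fails. If $0<\s<1$, then \eqref{excess} gives assumption (a) of Lemma \ref{count}. Proposition \ref{disl} with $\ep<1-\s$, rescaled to the unit sphere, gives assumption (b). Hence \eqref{conj1} holds.
\end{proof}

\appendix

\section{Zonal kernels on large spheres}

We collect here the facts on spherical harmonics used above. Let $P_n$ be the Gegenbauer polynomials of $\Sp^d$, normalized by $P_n(1)=1$. Let $\Omega_d(r)$ be the mean of $e^{ir\omega_1}$ over $\omega\in\Sp^{d-1}$. By the Funk--Hecke formula, a kernel $h(|x-y|)$ acts on the harmonics of degree $n$ on $S_R$ as multiplication by
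\begin{equation}\label{FH}
h^{(n)}:=d\omega_d\int_0^{\pi R}h\Big(2R\sin\frac r{2R}\Big)P_n\Big(\cos\frac rR\Big)\Big(R\sin\frac rR\Big)^{d-1}\ud r\,.
\end{equation}
If $\nu_n$ is the component of degree $n$ of a measure $\nu$, then $\iint h\ud\nu\ud\nu=\sum_nh^{(n)}\|\nu_n\|_{L^2}^2$.

\begin{lemma}\label{monotone}
For every finite signed measure $\nu$ on $S_R$, the function
\[
t\mapsto\frac1{a_R(t)}\iint e^{-t|x-y|^2}\ud\nu\ud\nu
\]
is non-decreasing.
\end{lemma}

\begin{proof}
The multipliers of the Gaussian kernel are $a_R(t)I_{n+\alpha}(2tR^2)/I_\alpha(2tR^2)$, where $\alpha=\frac{d-1}2$ and $I_\alpha$ is the modified Bessel function. Each ratio $I_{\lambda+1}/I_\lambda$ with $\lambda\ge\alpha$ is positive and increasing. Indeed, it is the logarithmic derivative of the log-convex function
\[
z^{-\lambda}I_\lambda(z)=c_\lambda\int_{-1}^1e^{zu}(1-u^2)^{\lambda-\frac12}\ud u\,.\qedhere
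\]
\end{proof}

\begin{lemma}\label{transfer}
Set $\lambda_n:=(2n+d-1)/(4\pi R)$. There is a Schwartz seminorm $\|\cdot\|$ such that, for all $R\ge1$ and all radial Schwartz functions $h$ on $\R^d$,
\[
|h^{(n)}-\hat h(\lambda_n)|\le\frac{\|h\|\,R^{-3/2}}{(1+\lambda_n)^{2d}}\,,\qquad\Big|\int h\ud\theta_R-\hat h(0)\Big|\le\|h\|R^{-2}.
\]
Moreover, if $X\subset S_R$ has $N$ points and $\nu=X-\mathrm dx$, then
\[
\sum_n(1+\lambda_n)^{-2d}\|\nu_n\|_{L^2}^2\le CN\big(1+\gamma([0,1])\big).
\]
\end{lemma}

\begin{proof}
Hilb's formula \cite[Theorem 8.21.12]{Sz} gives
\[
P_n(\cos\theta)=\Omega_d\big((n+\tfrac{d-1}2)\theta\big)+O(\theta^2)
\]
uniformly in $n\ge0$ and $\theta\in[0,\pi]$, the range $\theta\ge1$ being trivial. Inserting this in \eqref{FH}, we get $|h^{(n)}-\hat h(\lambda_n)|\le\|h\|R^{-2}$.

On functions of $q=|x-y|^2$, the Laplacian of $S_R$ acts as
\[
q(4-q/R^2)\,\partial_q^2+d(2-q/R^2)\,\partial_q\,.
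\]
So its powers applied to $h$ are bounded in $L^1(S_R)$, uniformly in $R$. It follows that $|h^{(n)}|+|\hat h(\lambda_n)|\le\|h\|(1+\lambda_n)^{-8d}$. The first estimate is a weighted geometric mean of these two bounds. The second is immediate from the formula for $\theta_R$.

For the last one, cover $S_R$ with bounded overlap by balls of diameter one. Let $n_i$ be the numbers of points of $X$ in them. The Sobolev embedding on these balls gives
\[
\Big|\sum_{x\in X}\varphi(x)\Big|\le C\Big(\sum_in_i^2\Big)^{1/2}\|\varphi\|_{H^d(S_R)}\,,\qquad\sum_in_i^2\le CN\big(1+\gamma([0,1])\big).
\]
The claim follows by duality.
\end{proof}

\end{document}
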